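\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[colorlinks=true,linkcolor=teal,citecolor=teal]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\sums}{\sideset{}{^{\ast}}\sum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sing}{SS}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

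\title{Shifted Convolutions of $\GL_3$ Hecke Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_\pi(n)$ be the Hecke eigenvalues of a cusp form for $\SL_3(\Z)$, and let $\eta>0$. For an arbitrary sequence $(a_n)$, we show that $\sum_{n\le N}a_n\lambda_\pi(n+h)$ saves a power of $N$ over the trivial bound for all but $O(N^{\eta})$ of the shifts $0\le h\le N$. This includes the $\GL_3\times\GL_3$ shifted convolution problem, where Miller's theorem leaves $N^{1/2+o(1)}$ possible exceptions and a power saving on average was known over $N^{1/6+\epsilon}$ consecutive shifts. The proof combines the equidistribution of horospheres, Vorono\u{\i} summation and Schatten norms. The character sums that arise are estimated by an uncertainty principle for perverse sheaves. As applications, we obtain power savings in almost all intervals of length $N^\eta$ and in almost all residue classes to any modulus $q\le N^{1-\eta}$.
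\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Main Results}
Let $\pi$ be a Hecke--Maa{\ss} cusp form for $\SL_3(\Z)$ with normalised Hecke eigenvalues $\lambda_\pi(n)$. Given a complex sequence $(a_n)_{n\le N}$, the \emph{shifted convolution problem} asks for cancellation in
\begin{equation}\label{eq:C}
\mathcal{C}_\pi(h)\coloneqq\sum_{n\le N}a_n\lambda_\pi(n+h),\qquad 0\le h\le N.
\end{equation}
The trivial bound is $O(N^{1/2}\|a\|_2)$. Such sums form the off-diagonal part of the second moment of $L(s,\pi)$. They are also what a Weyl shift makes of the non-linear additive twists studied by Kumar--Mallesham--Singh~\cite{KMS22} and Kaneko--Leung~\cite{KL23}.

On $\GL_2$, Wilton's bound and Parseval's identity show that the analogue of~\eqref{eq:C} saves $N^{\delta}$ for all but $O(N^{2\delta+\epsilon})$ shifts. On $\GL_3$, the available substitute is Miller's bound~\cite[Theorem~1.1]{Mil06}
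\begin{equation}\label{eq:Miller}
\sum_{n\le N}\lambda_\pi(n)e(\alpha n)\ll_{\pi,\epsilon}N^{\frac34+\epsilon},
\end{equation}
which is uniform in $\alpha\in\R$. The same argument now leaves $O(N^{1/2+2\delta+\epsilon})$ possible exceptions.

When $(a_n)$ comes from $\GL_2$, power savings for individual shifts are due to Munshi~\cite{Mun13} and Xi~\cite{Xi18}, following Pitt~\cite{Pit95}; Leung~\cite{Leu22} treats averages over arbitrary sets of shifts. When $(a_n)$ comes from $\GL_3$, the problem is open, and one averages over $h\le H$. For the divisor function $d_3$, Baier--Browning--Marasingha--Zhao~\cite{BBMZ12} save a power in the mean for $H\ge N^{1/6+\epsilon}$ and in mean square for $H\ge N^{1/3+\epsilon}$, while Matom\"aki--Radziwi\l\l--Tao~\cite{MRT19a} treat almost all shifts for $H\ge N^{8/33+\epsilon}$. For cusp forms, Pal--Pal~\cite{PP25} save a power in a smooth average, without absolute values, for $H\ge N^{1/6+\epsilon}$; see also~\cite{DLY24,HS25}, and~\cite{HS26} for general $(a_n)$. The methods of~\cite{MRT19b,Man23} reach far shorter ranges, but their savings are logarithmic. For recent work on divisor functions, see~\cite{Wal26}.

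Our main result gives a power saving as soon as the number of shifts is any power of $N$. The set of shifts is arbitrary.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta_0>0$ with the following property. Let $0<\eta\le1$, let $\mathcal{H}$ be a set of at least $N^\eta$ integers in $[0,N]$, and let $|c_h|\le1$. Then
\begin{equation*}
\sum_{n\le N}\Bigl|\sum_{h\in\mathcal{H}}c_h\lambda_\pi(n+h)\Bigr|^2\ll_{\pi,\eta}N^{1-\delta_0\eta^2}|\mathcal{H}|^2.
\end{equation*}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $0<\eta\le 1$ and $\delta=\delta_0\eta^2/3$. For every sequence $(a_n)$, the inequality
\begin{equation*}
|\mathcal{C}_\pi(h)|\le N^{\frac12-\delta}\|a\|_2
\end{equation*}
holds for all but $O_{\pi,\eta}(N^\eta)$ integers $h\in[0,N]$.
\end{corollary}

In particular, for any Hecke--Maa{\ss} cusp form $\pi'$ for $\SL_3(\Z)$, we have
\begin{equation*}
\sum_{n\le N}\lambda_{\pi'}(n)\lambda_\pi(n+h)\ll N^{1-\delta}
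\end{equation*}
outside a set of $O(N^\eta)$ shifts. Up to a factor $N^\epsilon$, the same holds with $\lambda_{\pi'}$ replaced by the coefficients of a cusp form of any rank, by any $d_k$, or by the von Mangoldt function.

For general $(a_n)$ the exceptional set cannot be empty, as $a_n=\overline{\lambda_\pi(n+h)}$ shows. We do not locate this set, so the problem for a prescribed shift remains open. The proof uses the cuspidality of $\pi$ and does not allow $d_3$ in place of $\lambda_\pi$.

The starting point is the iteration of Cauchy--Schwarz and Poisson summation in~\cite{ALM22,KL23}, which we regard as an estimate for a high Schatten norm; traces of Kloosterman matrices are also used in~\cite{BP26}. Factorable moduli in the circle method come from~\cite{Mun13}, and the use of mixing to control Fourier coefficients from~\cite{Ven10}. The passage from moments of character sums to a stratification follows Xu~\cite{Xu20} and Kowalski--Michel--Sawin~\cite{KMS20}. The new ingredients are an arrangement of the circle method in which a bounded Schatten norm already yields a saving, and the proof that this norm is bounded. The latter rests on Zhou's theorem~\cite{Zho24} on singular supports.

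\subsection{Heuristic Sketch}
This outline is informal and is not used later.

\subsubsection{Trivial Bound}
Let $F(x)\approx N^{-1/2}\sum_{n\sim N}\lambda_\pi(n)e(nx)$ and $P(x)=|\mathcal{H}|^{-1}\sum_hc_he(hx)$. We must improve the bound $\int_0^1|FP|^2\ll1$. That is, $F$ must not concentrate on the small set where $P$ is large.

\subsubsection{Covering the Circle}
We replace the integral by an average over fractions $a/q$, where $q=q_1rd$ is slightly larger than $\sqrt N$. Here $r\sim L$ is a fixed prime, $d\sim L^{11}$ is a varying prime, and $L$ is a tiny power of $N$. Some points are far from all such fractions. The equidistribution of horospheres shows that they carry little of the mass $|F|^2dx$.

\subsubsection{Vorono\u{\i} Summation}
We have $F(a/q)\approx q^{-1/2}\sum_mb_mS(\overline a,m;q)$ with $\|b\|_2\approx1$. Parseval's identity in $a$ and the large sieve in $d$ return exactly the trivial bound. Any further saving is therefore enough, provided that no step loses a power of $L$.

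\subsubsection{Splitting the Modulus}
Once the shifts are confined to one class modulo $rd$, the size of $P(a/q)$ depends only on $a$ modulo $q_1$. Our sum becomes a sum of traces $\tr(\Pi\varrho)$ on $\ell^2(\Z/q_1\Z)$. The operator $\Pi$ is built from $P$ and depends on $d$, while the positive matrix $\varrho$ is built from $b$. About $L$ different operators $\Pi$ are tested against the same $\varrho$.

\subsubsection{Cauchy--Schwarz}
For two such operators, a high Schatten norm of $\Pi\Pi'$ is bounded. Hence only a few directions are nearly fixed by both. On the other hand, the residue classes of $m$ modulo $r$ spread $\varrho$ over many orthogonal directions. This saves a power of $L$.

\subsubsection{Character Sums}
To bound the Schatten norm, we need square-root cancellation in a cyclic product of Kloosterman sums, outside a variety of large codimension. We compute high moments of this sum by iterating an operator on perverse sheaves. Each iteration lowers the weight, unless a sheaf and its transform are supported on the same hypersurface. A calculation with Poisson brackets confines such sheaves to a small diagonal set.

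\section{Conventions}
We write $e(x)=e^{2\pi ix}$, and $\one$ denotes an indicator function. A star restricts a sum to reduced residues, $\overline x$ is the inverse of $x$ to the modulus at hand, and $S(a,b;q)$ is the Kloosterman sum. A rational number whose denominator is prime to $q$ is identified with its residue modulo $q$. Its height is the larger of the absolute values of its numerator and denominator. Implied constants may depend on $\pi$, $\eta$ and a small number $\epsilon>0$. Constants implied in exponents, as in $R^{O(1)}$, are absolute. We assume that $N$ is large and that $\delta_0\le\frac12$.

\section{Applications}
This section assumes Theorem~\ref{thm:main} and the Rankin--Selberg bound~\eqref{eq:RS}.

\subsection{Shifted Convolutions}
We first prove Corollary~\ref{cor:main}. Suppose that the set $\mathcal{H}$ of exceptional shifts has at least $N^\eta$ elements. Choose $c_h$ with $c_h\mathcal{C}_\pi(h)=|\mathcal{C}_\pi(h)|$. Cauchy--Schwarz gives
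\begin{equation*}
|\mathcal{H}|N^{\frac12-\delta}\|a\|_2<\sum_{n\le N}a_n\sum_{h\in\mathcal{H}}c_h\lambda_\pi(n+h)\ll|\mathcal{H}|N^{\frac12-\frac{3\delta}{2}}\|a\|_2,
\end{equation*}
which is false for large $N$.

\subsection{Short Intervals and Progressions}
\begin{corollary}
Let $N^\eta\le H\le N$ and $q\le N^{1-\eta}$ be positive integers, and let $\alpha\in\R$. Then
\begin{align*}
\sum_{x\le N}\Bigl|\sum_{x<n\le x+H}\lambda_\pi(n)e(\alpha n)\Bigr|^2&\ll N^{1-\delta_0\eta^2}H^2,\\
\sum_{a\bmod q}\Bigl|\sum_{\substack{n\le N\\ n\equiv a\bmod q}}\lambda_\pi(n)\Bigr|^2&\ll\frac{N^{2-\delta_0\eta^2/4}}{q}.
\end{align*}
\end{corollary}

\begin{proof}
The first bound is the case $\mathcal{H}=\{1,\dots,H\}$, $c_h=e(\alpha h)$. For the second, let $K=\lceil N^{\eta/2}\rceil$ and replace $\lambda_\pi(n)$ by $K^{-1}\sum_{0\le j<K}\lambda_\pi(n+jq)$. This alters $O(K)$ terms in each class, at a total cost of $O(KN)$. Now apply Cauchy--Schwarz in $n$ and Theorem~\ref{thm:main}.
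\end{proof}

\subsection{Non-Linear Additive Twists}
\begin{corollary}
Let $f\colon[N,2N]\to\R$ satisfy $|f''|\le N^{-1-\eta}$. Then
\begin{equation*}
\sum_{N<n\le2N}\lambda_\pi(n)e(f(n))\ll N^{1-\delta_0\eta^2/18}.
\end{equation*}
\end{corollary}

\begin{proof}
For $h\le K=\lceil N^{\eta/2}\rceil$ we have $f(n+h)=f(n)+hf'(N)+O(N^{-\eta/2})$. The sum is thus
\begin{equation*}
\sum_{N<n\le2N-K}e(f(n))\frac1K\sum_{h\le K}e(hf'(N))\lambda_\pi(n+h)+O(N^{1-\frac\eta2}+\sqrt{KN}).
\end{equation*}
Apply Cauchy--Schwarz and Theorem~\ref{thm:main} with $2N$ and $\eta/3$.
\end{proof}

This covers $f(x)=\alpha x^\beta+\gamma x$ for $0<\beta<1$, uniformly in $\gamma$. When $\gamma=0$ and $\frac5{14}<\beta<\frac45$, the exponents in~\cite{KL23} are much better.

\section{Arithmetic Preliminaries}

\subsection{The Large Sieve}
If the points $\theta_i$ are $X^{-1}$-spaced modulo $1$, then~\cite[Theorem~7.7]{IK04}
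\begin{equation}\label{eq:LS}
\sum_i\Bigl|\sum_{m\le M}b_me(m\theta_i)\Bigr|^2\ll(X+M)\|b\|_2^2.
\end{equation}

\subsection{Schatten Norms}
For a matrix $A$, let $\|A\|_J$ be the $\ell^J$-norm of its singular values. This is a norm, and it does not increase when $A$ is multiplied by a contraction. If $\varrho$ is positive semidefinite, then H\"older's inequality gives
\begin{equation}\label{eq:Holder}
|\tr(A\varrho)|\le\|A\|_J(\tr\varrho)^{1-\frac1J}\|\varrho\|_\infty^{\frac1J}.
\end{equation}

\subsection{Character Sums}
Let $q$ be squarefree. For $h,s\in\Z/q\Z$, define operators on $\ell^2(\Z/q\Z)$ by
\begin{gather*}
(E_h\xi)(a)=e\Bigl(\frac{ha}q\Bigr)\xi(a),\qquad(T_s\xi)(x)=\xi(x+s),\\
(V\xi)(a)=\frac{\one_{(a,q)=1}}{\sqrt q}\sums_{x\bmod q}e\Bigl(\frac{\overline{ax}}q\Bigr)\xi(x),\qquad U_s=VT_sV^*.
\end{gather*}
All four are contractions. For even $J$ and $\bh=(h_1,\dots,h_J)$, put
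\begin{equation*}
t_q(\bh;s)\coloneqq\tr(E_{h_1}U_sE_{h_2}U_s^*\cdots E_{h_{J-1}}U_sE_{h_J}U_s^*),
\end{equation*}
so that $|t_q|\le q$. When $q=p$ is prime and $s=1$, we write $t(\bh;\psi)$ for the same trace formed with a nontrivial character $\psi$ of $\F_p$ in place of $e(\cdot/p)$. The next result is proved in Appendix~\ref{app}.

\begin{theorem}\label{thm:trace}
Let $k\ge1$ and $J=8k+2$. There are a constant $C_k$ and finitely many polynomials $\Phi_i\in\Z[X_1,\dots,X_J]$, whose common zero set $\mathcal{Z}\subset\C^J$ has codimension at least $k$, such that
\begin{equation*}
|t(\bh;\psi)|\le C_k
\end{equation*}
for all $p$, all $\psi$, and all $\bh\in\F_p^J$ at which some $\Phi_i$ does not vanish.
\end{theorem}

\begin{corollary}\label{cor:Schatten}
Let $\mathcal{A},\mathcal{A}'\subset\Q$ be finite sets with at least $X^{1/k}$ elements each, and let $s\in\Q^\times$. Suppose that $s$ and the elements of both sets have height at most $X^A$. Let
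\begin{equation*}
\mathcal{D}=\frac1{|\mathcal{A}|}\sum_{h\in\mathcal{A}}c_hE_h,\qquad\mathcal{D}'=\frac1{|\mathcal{A}'|}\sum_{h\in\mathcal{A}'}c_h'E_h,\qquad|c_h|,|c'_h|\le1.
\end{equation*}
Then, with $J=8k+2$ and with $q$ running over squarefree integers prime to all the denominators,
\begin{equation*}
\sum_{q\le X}\|\mathcal{D}U_s\mathcal{D}'\|_J\ll_{k,A,\epsilon}X^{1+\epsilon}.
\end{equation*}
\end{corollary}

\begin{proof}
We have
\begin{equation*}
\|\mathcal{D}U_s\mathcal{D}'\|_J^J=\tr\bigl((\mathcal{D}^*\mathcal{D}U_s\mathcal{D}'\mathcal{D}'^*U_s^*)^{J/2}\bigr)\le\mathbb{E}\,|t_q(\bh;s)|.
\end{equation*}
Here the $h_i$ are independent, and $h_i$ is the difference of two independent uniform elements of $\mathcal{A}$ or $\mathcal{A}'$, according as $i$ is odd or even. No $h_i$ takes any value with probability more than $X^{-1/k}$. It follows that $\bh/s\in\mathcal{Z}$ with probability $O_k(X^{-1})$. This is seen by induction on the number of variables, since an irreducible variety either lies in a hyperplane $h_1=\mathrm{const}$ or meets each such hyperplane properly. For these $\bh$ we use $|t_q|\le X$.

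Otherwise some $\Phi_i(\bh/s)$ is nonzero. Let $n$ be the product of its numerator and the numerator of $s$, so that $\log|n|\ll_{k,A}\log X$. By the Chinese Remainder Theorem, $t_q$ is a product of traces modulo the primes $p\mid q$, formed with $\psi_p(x)=e(\overline{q/p}\,x/p)$. If $p\nmid n$, the substitution $x\mapsto sx$, $a\mapsto a/s$ shows that the factor at $p$ is $t(\bh/s;\psi_p)$, which is at most $C_k$ in size. Hence $|t_q|\ll q^\epsilon(q,n)$, and $\sum_{q\le X}|t_q|\ll X^{1+2\epsilon}$. H\"older's inequality in $q$ finishes the proof.
\end{proof}

\section{Automorphic Preliminaries}

\subsection{Hecke Eigenvalues}
Let $\lambda_\pi(m,n)$ be the Fourier--Whittaker coefficients of $\pi$, so that $\lambda_\pi(1,n)=\lambda_\pi(n)=\overline{\lambda_\pi(n,1)}$; see~\cite{Gol06}. We use the Rankin--Selberg and Kim--Sarnak~\cite{Kim03} bounds
\begin{equation}\label{eq:RS}
\sum_{n\le X}|\lambda_\pi(n)|^2\ll X,\qquad\lambda_\pi(m,n)\ll(mn)^{\frac5{14}+\epsilon}.
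\end{equation}
The Hecke relation $\lambda_\pi(m,m_0)=\sum_{j\mid(m,m_0)}\mu(j)\lambda_\pi(m/j,1)\lambda_\pi(1,m_0/j)$, together with~\eqref{eq:RS} and~\eqref{eq:Miller}, gives
\begin{equation}\label{eq:m0}
\sum_{m\le X}|\lambda_\pi(m,m_0)|^2\ll m_0^{\frac57+\epsilon}X,\qquad\sum_{m\le X}\lambda_\pi(m,m_0)e(\alpha m)\ll m_0X^{\frac34+\epsilon}.
\end{equation}

\subsection{$\GL_3$ Vorono\u{\i} Summation}
\begin{lemma}[Miller--Schmid~\cite{MS06}]\label{lem:Voronoi}
Let $(a,q)=1$, and let $w\in C_c^\infty((0,\infty))$ have Mellin transform $\widetilde w$. Then
\begin{multline*}
\sum_n\lambda_\pi(n)e\Bigl(\frac{an}q\Bigr)w(n)=q\sum_\pm\sum_{m_0\mid q}\sum_{m\ge1}\frac{\lambda_\pi(m,m_0)}{mm_0}S\Bigl(\overline a,\pm m;\frac q{m_0}\Bigr)\\
\times\frac1{2\pi i}\int_{(\sigma)}\Bigl(\frac{m_0^2m}{q^3}\Bigr)^{-s}\gamma_\pm(s)\widetilde w(-s)\,ds
\end{multline*}
for $\sigma>-\frac9{14}$. The functions $\gamma_\pm$ depend only on $\pi$. They are holomorphic in this half-plane and have polynomial growth on vertical strips.
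\end{lemma}

The stated range of $\sigma$ uses the Kim--Sarnak bound at the archimedean place.

\subsection{Expanding Horospheres}
Fix $W\in C_c^\infty((0,\infty))$ and put
\begin{equation}\label{eq:F}
F(x)\coloneqq\frac1{\sqrt N}\sum_n\lambda_\pi(n)W\Bigl(\frac nN\Bigr)e(nx).
\end{equation}
Let $\Omega=[-\frac1{10},\frac1{10}]\times[1,2]$. Below, $v$ is a row vector and $z,\theta$ are column vectors. Let $g\in\SL_2(\R)$, and let $v\in\Z^2$ be primitive with $vg=(y',y)\in\sqrt N\,\Omega$. Choose $\gamma\in\SL_2(\Z)$ with bottom row $v$ and write
\begin{equation}\label{eq:xg}
\gamma g=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}y^{-1}&0\\y'&y\end{pmatrix}.
\end{equation}
Then $x=x_g(v)$ is well defined modulo $1$.

\begin{lemma}\label{lem:horo}
There are weights $\mathfrak{m}_g(v)\ge0$, supported on the $v\in\Z^2$ with $vg\in\sqrt N\,\Omega$, that have the following properties.
\begin{enumerate}
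\item[(a)] For a suitable Haar measure and every measurable $f\ge0$ on $\R/\Z$,
\begin{equation*}
\int_{\SL_2(\Z)\backslash\SL_2(\R)}\sum_{v\text{ primitive}}\mathfrak{m}_g(v)f(x_g(v))\,dg=\int_0^1|F(x)|^2f(x)\,dx.
\end{equation*}
\item[(b)] We have $\sum_v\mathfrak{m}_g(v)\ll1$.
\item[(c)] There are an absolute constant $\vartheta>0$ and an $\SL_2(\Z)$-invariant function $\kappa$ on $\Q^2$ such that, for $\theta\in n^{-1}\Z^2$,
\begin{equation*}
\sum_v\mathfrak{m}_g(v)e(v\theta)=\kappa(\theta)+O\bigl((n\|g\|)^{O(1)}N^{-\vartheta}\bigr).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=\mathrm{PGL}_3(\R)=\SL_3(\R)$. Write $[h]=\diag(h,1)$ for $h\in\GL_2(\R)$, and $u(z)=\left(\begin{smallmatrix}I&z\\0&1\end{smallmatrix}\right)$. A smooth vector $\phi$ in the cuspidal representation generated by $\pi$ is bounded, as are all its derivatives. It has the expansion~\cite{Cog04,Gol06}
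\begin{equation*}
\phi(X)=\sum_{\gamma}\sum_{m\ge1}\sum_{n\ne0}\frac{\lambda_\pi(m,|n|)}{m|n|}\mathcal{W}_\phi\bigl([\diag(mn,m)\gamma]X\bigr),
\end{equation*}
where $\gamma$ runs over $\left(\begin{smallmatrix}1&\Z\\0&1\end{smallmatrix}\right)\backslash\SL_2(\Z)$ and $\mathcal{W}_\phi$ is the Whittaker function. The functions $h\mapsto\mathcal{W}_\phi([h])$ include every smooth function on $\GL_2(\R)$ that transforms on the left by $e(x)$ under $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and is compactly supported modulo these matrices~\cite{Jac10,Kem15}. Fix a smooth $\omega$ supported in $\Omega$ with $\|\omega\|_2=1$, and choose $\phi$ with
\begin{equation*}
\mathcal{W}_\phi([h])=e(h_{12}/h_{22})\,\det h\;W(\det h)\,\omega(h_{21},h_{22}).
\end{equation*}
Indexing the terms by $m$ times the bottom row of $\gamma$, we obtain
\begin{equation*}
\phi\bigl(u(z)[g/\sqrt N]\bigr)=\sum_v\mathcal{G}_g(v)e(vz).
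\end{equation*}
Here $\mathcal{G}_g(v)=0$ unless $vg\in\sqrt N\,\Omega$, and for primitive $v$ we have
\begin{equation*}
\mathcal{G}_g(v)=N^{-1/2}F(x_g(v))\,\omega(vg/\sqrt N).
\end{equation*}
Put $\mathfrak{m}_g=|\mathcal{G}_g|^2$. Part (a) follows by unfolding, since $dx\,dy'\,dy$ is a Haar measure in the coordinates~\eqref{eq:xg}. Part (b) is Parseval's identity.

For (c), let $\mathbf{a}=[N^{-1/2}I]$ and $\Psi(X)=\phi(u(\theta)X[g])\overline{\phi(X[g])}$. The sum in question equals $\int_{[0,1]^2}\Psi(u(z)\mathbf{a})\,dz$. The function $\Psi$ is left invariant under $u(\Z^2)$ and under the principal congruence subgroup $\Gamma(n^2)$, and its derivatives of order $j$ are $O(\|g\|^{2j})$. Let $\kappa(\theta)$ be its mean value on $\Gamma(n^2)\backslash G$. This does not depend on $g$, and the substitution $X\mapsto[\gamma]X$ shows that $\kappa(\gamma\theta)=\kappa(\theta)$.

It remains to apply Margulis' thickening argument~\cite{KM96}. Let $\chi_1\in C_c^\infty(\R^2)$ have integer translates summing to $1$. Let $\chi_2\ge0$ be a bump function of mass $1$ on the block lower triangular subgroup, supported within $\rho$ of the identity. Put $\chi(u(z)p)=\chi_1(z)\chi_2(p)$. Since $\mathbf{a}^{-1}p\mathbf{a}$ is within $O(\rho)$ of the identity, our integral equals
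\begin{equation*}
\int_G\chi(X)\Psi(X\mathbf{a})\,dX+O(\rho\|g\|^2).
\end{equation*}
The main term is a matrix coefficient of $L^2(\Gamma(n^2)\backslash G)$. In any unitary representation of $\SL_3(\R)$ without invariant vectors, matrix coefficients of smooth vectors at $\mathbf{a}$ are $O(N^{-\vartheta'})$ times Sobolev norms of fixed order, with $\vartheta'>0$ absolute~\cite{KM96,Oh02}. The main term is therefore $\kappa(\theta)+O((n\|g\|/\rho)^{O(1)}N^{-\vartheta'})$. Take $\rho$ to be a small negative power of $N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Smoothing}
Fix $W$ supported in $[\frac12,2]$ with $\sum_{j\ge0}W(n/2^j)=1$ for $n\ge1$. Define $F$ by~\eqref{eq:F}, and put
\begin{equation*}
H=|\mathcal{H}|,\qquad P(x)=\frac1H\sum_{h\in\mathcal{H}}c_he(hx).
\end{equation*}

\begin{proposition}\label{prop:main}
If $\mathcal{H}\subset[0,N^2]$ and $H\ge N^\eta/4$, then $\int_0^1|FP|^2\ll N^{-\delta_0\eta^2}$.
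\end{proposition}

To deduce Theorem~\ref{thm:main}, split $\lambda_\pi$ into pieces at the scales $2^j\le4N$, extend the sum over $n$ to $\Z$, and apply Parseval's identity. We use Proposition~\ref{prop:main}, with $\overline{c_h}$ in place of $c_h$, when $2^j\ge\sqrt N$. For smaller scales we use $\int_0^1|F|^2\ll1$.

We now prove the proposition. Let $\delta_1,\delta_2>0$ be small absolute constants, and set
\begin{gather*}
k=\lceil2/\eta\rceil,\qquad J=8k+2,\qquad L=N^{\delta_1\eta},\qquad R=L^{\delta_2/J},\\
Y=L^5,\qquad D=LY^2,\qquad Q=Y\sqrt N,\qquad Q_0=\frac Q{LD},\qquad M=Q^3N^{\epsilon-1}=Q_0D^2N^\epsilon.
\end{gather*}
The letter $d$ always denotes a prime in $[D,2D]$, and $r$ a prime in $[L,2L]$. We write $A\preccurlyeq B$ for $A\ll N^{O(\epsilon)}B$, and $A\lll B$ for $A\preccurlyeq R^{O(1)}B$.

\subsection{Covering the Circle}
\begin{lemma}\label{lem:cover}
For every $r$, we have
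\begin{equation*}
\int_0^1|FP|^2\ll\frac1L+\frac{L\log N}{Y^2}\sum_d\sum_{\substack{Q/2\le q\le5Q\\ rd\mid q}}\ \sums_{a\bmod q}\int_{|\beta|\le2/N}\Bigl|(FP)\Bigl(\frac aq+\beta\Bigr)\Bigr|^2d\beta.
\end{equation*}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:horo}(a) with $f=|P|^2\le1$, using the standard fundamental domain. The $g$ with $\|g\|>L$ have measure $O(L^{-2})$, so their contribution is admissible by (b). Fix $g$ with $\|g\|\le L$.

For $v\in\Z^2$ with $r\nmid v$, let $\mathcal{N}(v)$ be the set of primitive $w\in\Z^2$ such that
\begin{equation*}
wg\in[Y,2Y]\times[-Y,Y],\qquad r\mid\det(w,v).
\end{equation*}
The first condition describes a parallelogram of area $2Y^2$ within $O(YL)$ of the origin. By M\"obius inversion, it contains $2Y^2/(\zeta(2)(r^2-1))+O(YL\log L)$ primitive vectors in each nonzero class modulo $r$. Hence $|\mathcal{N}(v)|\asymp Y^2/L$. Put
\begin{equation*}
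\nu(v)=\#\{(d,w):d\nmid v,\ w\in\mathcal{N}(v),\ d\mid\det(w,v)\},\qquad\nu_0(v)=\sum_d\frac{|\mathcal{N}(v)|}{d+1}\asymp\frac{Y^2}{L\log D}.
\end{equation*}
Let $\Xi(v)=(1-\nu(v)/\nu_0(v))^2$ if $r\nmid v$, and $\Xi(v)=0$ otherwise. For primitive $v$ we have
\begin{equation}\label{eq:Chebyshev}
1\le2\nu(v)/\nu_0(v)+4\Xi(v).
\end{equation}

Distinct $w,w'\in\mathcal{N}(v)$ satisfy $0<|\det(w,w')|\le4Y^2<d$, so they span distinct lines modulo $d$. Thus each $d$ contributes at most $1$ to $\nu(v)$. Let $\gamma$ be uniformly distributed in $\SL_2(\Z/r\prod d\,\Z)$, and let $v$ lie in the support of $\mathfrak{m}_g$, with $r\nmid v$. Given $\gamma$ modulo $r$, the quantity $\nu(v\gamma)$ is a sum of independent Bernoulli variables with means $|\mathcal{N}(v\gamma)|/(d+1)$, one for each $d\nmid v$. Only $O(\log N)$ primes divide $v$. Therefore
\begin{equation*}
\mathbb{E}\,\Xi(v\gamma)\ll\frac{L\log D}{Y^2}+\Bigl(\frac{\log^2N}D\Bigr)^2\ll\frac1L.
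\end{equation*}
On expanding the square, $\Xi$ becomes a sum of $O(D^2)$ bounded functions, each periodic modulo some $rdd'$. It is thus a combination of characters $e(v\theta)$ whose denominators and total weight are at most $L^{O(1)}$. By Lemma~\ref{lem:horo}(c), replacing $\Xi(v)$ by $\Xi(v\gamma)$ with $\gamma\in\SL_2(\Z)$ changes $\sum_v\mathfrak{m}_g(v)\Xi(v)$ by $O(L^{O(1)}N^{-\vartheta})$. This is $O(1/L)$ for small $\delta_1$. Averaging over $\gamma$ and using (b), we conclude that
\begin{equation*}
\sum_v\mathfrak{m}_g(v)\Xi(v)\ll1/L.
\end{equation*}

Finally, let $v$ be primitive with $\mathfrak{m}_g(v)\ne0$, and let $(d,w)$ be counted by $\nu(v)$. In the notation of~\eqref{eq:xg}, write $w=(q,-a)\gamma$. Then $(a,q)=1$, the integer $q=\det(w,v)$ is divisible by $rd$, and
\begin{equation*}
wg=\bigl(q/y+(qx-a)y',\ (qx-a)y\bigr).
\end{equation*}
Since $|y'|\le y/10$, we get $0.9Yy\le q\le2.1Yy$ and $|x-a/q|\le Y/(qy)\le2/N$. Hence $\nu(v)$ is at most the number of triples $(d,q,a)$ with $Q/2\le q\le5Q$, $rd\mid q$, $(a,q)=1$ and $|x_g(v)-a/q|\le2/N$. Insert~\eqref{eq:Chebyshev} and apply Lemma~\ref{lem:horo}(a) once more.
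\end{proof}

\subsection{Vorono\u{\i} Summation}
Let $Q/2\le q\le5Q$ and $|\beta|\le2/N$. Apply Lemma~\ref{lem:Voronoi} with $w(n)=W(n/N)e(n\beta)$. Taking $\sigma$ large shows that the terms with $m_0^2m>M$ are negligible. For the others we take $s=-\frac58+it$ and truncate to $|t|\le N^\epsilon$. By Cauchy--Schwarz,
\begin{equation}\label{eq:dual}
\Bigl|F\Bigl(\frac aq+\beta\Bigr)\Bigr|^2\preccurlyeq\sum_\pm\int_{|t|\le N^\epsilon}\sum_{m_0\mid q}\frac1q\Bigl|\sum_mb_mS\Bigl(\overline a,\pm m;\frac q{m_0}\Bigr)\Bigr|^2dt+N^{-10},
\end{equation}
where
\begin{equation*}
b_m=\frac{\lambda_\pi(m,m_0)}{m^{1/2+it}}\Bigl(\frac{m_0^2m}M\Bigr)^{\frac18}\one_{m_0^2m\le M}.
\end{equation*}
Put $\widehat b(\theta)=\sum_mb_me(\pm m\theta)$. By~\eqref{eq:RS}, \eqref{eq:m0} and partial summation,
\begin{equation}\label{eq:b}
\|b\|_2^2\preccurlyeq m_0^{\frac57},\qquad|b_m|^2\preccurlyeq m_0^2M^{-\frac14},\qquad|\widehat b(\theta)|\preccurlyeq m_0^2M^{\frac14}.
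\end{equation}
The same bounds hold for the sequence $b_m'=b_mm/M$.

We now choose $r$, as in Gallagher's larger sieve~\cite{Gal71}. A nonzero difference $m-m'$ has $O(\log N)$ prime factors. Thus for $m_0\le R$,
\begin{equation*}
\sum_r\sum_{i\bmod r}\Bigl(\sum_{m\equiv i\bmod r}|b_m|^2\Bigr)^2\ll L\sum_m|b_m|^4+\|b\|_2^4\log N\lll1.
\end{equation*}
Summing over $m_0$, we can fix a prime $r$ such that
\begin{equation}\label{eq:r}
\sum_{m\equiv i\bmod r}|b_m|^2\lll L^{-\frac12}\qquad\text{for all $i$ and all $m_0\le R$.}
\end{equation}
This choice does not depend on $t$.

Fix $\beta$, $t$ and the sign, and absorb $e(h\beta)$ into $c_h$. Put
\begin{equation*}
\mathcal{S}(q,m_0)\coloneqq\frac1q\sums_{a\bmod q}\Bigl|P\Bigl(\frac aq\Bigr)\Bigr|^2\Bigl|\sum_mb_mS\Bigl(\overline a,\pm m;\frac q{m_0}\Bigr)\Bigr|^2.
\end{equation*}
Our goal is the estimate
\begin{equation}\label{eq:goal}
\sum_d\sum_{Q_0/8\le q_0\le5Q_0}\ \sum_{m_0\mid q_0rd}\mathcal{S}(q_0rd,m_0)\preccurlyeq\frac{Q^2}L\bigl(R^{-\frac27}+R^{O(1)}L^{-\frac1{4J}}\bigr).
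\end{equation}
The range of $q_0$ covers all the moduli in Lemma~\ref{lem:cover}.

\subsection{Discarding Atypical Moduli}
Using $|P|\le1$, opening the Kloosterman sum and applying Parseval's identity in $\overline a$, we have
\begin{equation}\label{eq:trivial}
\mathcal{S}(q,m_0)\le\sums_{x\bmod q/m_0}\Bigl|\widehat b\Bigl(\frac x{q/m_0}\Bigr)\Bigr|^2.
\end{equation}
For fixed $m_0$, the denominators here are multiples of $r/(r,m_0)$ of size $O(Q/m_0)$. Each of them arises from $O(N^\epsilon)$ pairs $(d,q_0)$. By~\eqref{eq:LS}, the terms of~\eqref{eq:goal} with $m_0>R$ contribute
\begin{equation*}
\preccurlyeq\sum_{m_0>R}m_0^{\frac57}\Bigl(\frac{(r,m_0)Q^2}{Lm_0^2}+\frac M{m_0^2}\Bigr)\preccurlyeq\frac{Q^2}LR^{-\frac27}.
\end{equation*}

From now on $m_0\le R$, so that $m_0\mid q_0$. For fixed $q_0$, the fractions in~\eqref{eq:trivial} are $(4q_0rD^2)^{-1}$-spaced as $d$ varies. Thus
\begin{equation}\label{eq:fixedq0}
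\sum_d\mathcal{S}(q_0rd,m_0)\preccurlyeq RQ_0LD^2=\frac R{Q_0}\cdot\frac{Q^2}L,
\end{equation}
and a single $d$ contributes $\preccurlyeq R(Q+M)\preccurlyeq RQ_0D^2$, which is smaller by a factor $L$. We may therefore discard the $d$ that divide $q_0$ and the $O(Q_0/L)$ values of $q_0$ divisible by $r$. We may also discard the $O(Q_0R^{-3})$ values of $q_0$ whose squarefull part exceeds $R^6$.

Write $q_0=q_1q_2$, where $q_1$ is the product of the primes that divide $q_0$ exactly once and do not divide $m_0$. Then
\begin{equation*}
q_1\text{ is squarefree},\qquad(q_1,q_2rd)=1,\qquad m_0\mid q_2,\qquad q_2\le R^7.
\end{equation*}
It suffices to bound the contribution of each pair $(m_0,q_2)$ by $\lll Q^2L^{-1-1/(4J)}$. We fix this pair.

One more set of moduli has to be removed. Put
\begin{equation*}
C_i(h)=\sum_{m\equiv i\bmod r}b_m\overline{b_{m+h}},\qquad\mathcal{E}(q_1)=\sum_{n\ne0}\sum_{i\bmod r}|C_i(nq_1)|.
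\end{equation*}
Parseval's identity gives $\sum_{i,h}|C_i(h)|^2\le\|\widehat b\|_\infty^2\|b\|_2^2\lll M^{1/2}$. By the divisor bound and Cauchy--Schwarz, $\sum_{q_1}\mathcal{E}(q_1)\lll L^{1/2}M^{3/4}$. The number of $q_1$ with $\mathcal{E}(q_1)>1/L$ is therefore $\lll L^{3/2}M^{3/4}\le Q_0/L$, since $\delta_1$ is small. By~\eqref{eq:fixedq0}, we may assume that
\begin{equation}\label{eq:E}
\mathcal{E}(q_1)\le1/L\qquad\text{for both $b$ and $b'$.}
\end{equation}

\subsection{Splitting the Modulus}
Let $q=q_1q_2rd$ and $f=f_d=q_2d/m_0$, so that $q/m_0=q_1rf$. Split $\mathcal{H}$ into its residue classes $\mathcal{K}$ modulo $q_2rd$. By Cauchy--Schwarz,
\begin{equation*}
\Bigl|P\Bigl(\frac aq\Bigr)\Bigr|^2\le\sum_{\mathcal{K}}\frac{|\mathcal{K}|}H\Bigl|\frac1{|\mathcal{K}|}\sum_{h\in\mathcal{K}}c_he\Bigl(\frac{ha\,\overline{q_2rd}}{q_1}\Bigr)\Bigr|^2.
\end{equation*}
We have $q_2rd\le L^{13}$ and $H\ge L^{28}$. The classes with $|\mathcal{K}|<\sqrt H$ thus contribute at most $1/L$ to the right-hand side, which is admissible by~\eqref{eq:fixedq0}. We keep only the other classes. On $\ell^2(\Z/q_1\Z)$, define
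\begin{equation*}
\alpha_d=\frac1{q_2rd(rf)^2},\qquad\mathcal{D}_{\mathcal{K}}=\frac1{|\mathcal{K}|}\sum_{h\in\mathcal{K}}c_hE_{\alpha_dh},\qquad\Delta_d=\sum_{\mathcal{K}}\frac{|\mathcal{K}|}H\mathcal{D}_{\mathcal{K}}^*\mathcal{D}_{\mathcal{K}}.
\end{equation*}

By the Chinese Remainder Theorem,
\begin{equation*}
\sum_mb_mS(\overline a,\pm m;q_1rf)=\sums_{z\bmod rf}e\Bigl(\frac{\overline{azq_1^2}}{rf}\Bigr)\sums_{x\bmod q_1}e\Bigl(\frac{\overline{ax(rf)^2}}{q_1}\Bigr)\widehat b\Bigl(\frac x{q_1}+\frac z{rf}\Bigr).
\end{equation*}
We extend the sum over $\overline a$ modulo $q_2rd$ to all residues and apply Parseval's identity. We also replace $a(rf)^2$ by $a$ modulo $q_1$. What remains of $\mathcal{S}(q,m_0)$ is then at most
\begin{equation}\label{eq:split}
\sums_{y\bmod f}\ \sum_{j\bmod r}\langle\Delta_dV\xi,V\xi\rangle,\qquad\text{where}\quad\xi(x)=\widehat b\Bigl(\frac x{q_1}+\frac jr+\frac yf\Bigr).
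\end{equation}

For $\theta\in\R$, define vectors and a positive semidefinite matrix by
\begin{equation*}
\xi_{j,\theta}(x)=\widehat b\Bigl(\frac x{q_1}+\frac jr+\frac\theta{q_1r}\Bigr),\qquad\varrho(\theta)=\sum_{j\bmod r}\xi_{j,\theta}\xi_{j,\theta}^*.
\end{equation*}
They do not depend on $d$. Write $yq_1r=u+nf$ with $0\le u<f$. Then
\begin{equation*}
\frac yf\equiv\frac{u/f}{q_1r}+\frac{n\overline r}{q_1}+\frac{n\overline{q_1}}r\pmod1,\qquad n\overline r\equiv-u\overline{rf}\pmod{q_1}.
\end{equation*}
The vector in~\eqref{eq:split} is thus $T_{-u/(rf)}\xi_{j+n\overline{q_1},\,u/f}$. Hence~\eqref{eq:split} equals
\begin{equation}\label{eq:traces}
\sum_{\substack{0\le u<f_d\\(u,f_d)=1}}\tr\Bigl(\Pi_{d,u}\,\varrho\Bigl(\frac u{f_d}\Bigr)\Bigr),\qquad\Pi_{d,u}\coloneqq T_{u/(rf_d)}V^*\Delta_dVT_{-u/(rf_d)}.
\end{equation}
Note that $0\le\Pi_{d,u}\le1$. Let $\Sigma$ be the sum of~\eqref{eq:traces} over the remaining $q_1$ and $d$.

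\subsection{The Spectrum of $\varrho$}
Let $\varrho'(\theta)$ be the matrix formed from $b'$ in place of $b$.

\begin{lemma}\label{lem:rho}
For all $\theta$ we have $\tr\varrho(\theta)\lll Q_0L$ and $\|\varrho(\theta)\|_\infty\lll Q_0L^{1/2}$. The same holds for $\varrho'(\theta)$.
\end{lemma}

\begin{proof}
By orthogonality in $j$, we have $\varrho(\theta)=r\sum_{i\bmod r}\zeta_i\zeta_i^*$, where
\begin{equation*}
\zeta_i(x)=\sum_{m\equiv i\bmod r}b_me\Bigl(\pm m\Bigl(\frac x{q_1}+\frac\theta{q_1r}\Bigr)\Bigr).
\end{equation*}
The nonzero eigenvalues of $\varrho(\theta)/(q_1r)$ are those of the Gram matrix $(\langle\zeta_i,\zeta_{i'}\rangle/q_1)_{i,i'}$. Its entries are sums over pairs $m\equiv m'$ modulo $q_1$. The pairs $m=m'$ give the diagonal matrix with entries $\sum_{m\equiv i}|b_m|^2$. The other pairs give a matrix whose entries have absolute values summing to at most $\mathcal{E}(q_1)$. Now use~\eqref{eq:b}, \eqref{eq:r} and~\eqref{eq:E}.
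\end{proof}

\subsection{Cauchy--Schwarz}
Divide $[0,1)$ into $B=\lceil D^2/L\rceil$ equal intervals $I$. Let $\mathcal{P}_I$ be the set of pairs $(d,u)$ with $(u,f_d)=1$ and $u/f_d\in I$. It does not depend on $q_1$. These fractions are distinct and $(4q_2D^2)^{-1}$-spaced, so $|\mathcal{P}_I|\lll L$. Let $\Pi_I$ be the sum of $\Pi_{d,u}$ over the $(d,u)\in\mathcal{P}_I$ with $d\nmid q_1$.

For $\theta_0\in I$, every smooth vector-valued function $\varphi$ satisfies
\begin{equation*}
\|\varphi(\theta_0)\|^2\le2B\int_I\|\varphi\|^2+\frac2B\int_I\|\varphi'\|^2.
\end{equation*}
We apply this to $\varphi(\theta)=\Pi_{d,u}^{1/2}\xi_{j,\theta}$. Differentiation in $\theta$ replaces $b$ by $b'$ and produces a factor of size $M/(q_1r)\lll B$. Therefore
\begin{equation}\label{eq:cells}
\Sigma\lll\sum_I\sum_{q_1}\ \sup_\theta\bigl(\tr(\Pi_I\varrho(\theta))+\tr(\Pi_I\varrho'(\theta))\bigr).
\end{equation}
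By Cauchy--Schwarz, \eqref{eq:Holder} and Lemma~\ref{lem:rho},
\begin{equation}\label{eq:CS}
\tr(\Pi_I\varrho)^2\le\tr\varrho\cdot\tr(\Pi_I^2\varrho)\lll(Q_0L)^2\Bigl(L+L^{-\frac1{2J}}\sum_{(d,u)\ne(d',u')}\|\Pi_{d,u}\Pi_{d',u'}\|_J\Bigr),
\end{equation}
where the pairs are those occurring in $\Pi_I$. The same bound holds for $\varrho'$.

Fix two distinct pairs, and put $s=u'/(rf_{d'})-u/(rf_d)\ne0$. The operators $\mathcal{D}_{\mathcal{K}}$ are normal contractions, so
\begin{equation*}
\|\Pi_{d,u}\Pi_{d',u'}\|_J\le\|\Delta_dU_s\Delta_{d'}\|_J\le\sum_{\mathcal{K},\mathcal{K}'}\frac{|\mathcal{K}||\mathcal{K}'|}{H^2}\|\mathcal{D}_{\mathcal{K}}U_s\mathcal{D}_{\mathcal{K}'}\|_J.
\end{equation*}
The number $s$ and the sets $\alpha_d\mathcal{K}$ and $\alpha_{d'}\mathcal{K}'$ do not depend on $q_1$, and all heights are at most $Q_0^{O(1)}$. Both sets have at least $\sqrt H\ge(5Q_0)^{1/k}$ elements. Corollary~\ref{cor:Schatten} with $X=5Q_0$ therefore yields
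\begin{equation}\label{eq:average}
\sum_{q_1}\|\Pi_{d,u}\Pi_{d',u'}\|_J\preccurlyeq Q_0,
\end{equation}
where the sum is over $q_1$ prime to $dd'$.

\subsection{Endgame}
By~\eqref{eq:CS}, \eqref{eq:average} and Cauchy--Schwarz in $q_1$, each interval $I$ contributes $\lll Q_0^2L^{2-1/(4J)}$ to~\eqref{eq:cells}. Hence
\begin{equation*}
\Sigma\lll\frac{D^2}L\cdot Q_0^2L^{2-\frac1{4J}}=\frac{Q^2}L\cdot L^{-\frac1{4J}}.
\end{equation*}
This proves~\eqref{eq:goal}. Since $Q^2=Y^2N$, Lemma~\ref{lem:cover} and~\eqref{eq:dual} now give
\begin{equation*}
\int_0^1|FP|^2\preccurlyeq L^{-1}+R^{-\frac27}+R^{O(1)}L^{-\frac1{4J}}.
\end{equation*}
For small $\delta_2$, the middle term dominates. As $J\le26/\eta$, we have $R\ge N^{\delta_1\delta_2\eta^2/26}$. Taking $\epsilon$ small in terms of $\eta$ proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:main}.\qed

\appendix

\section{Computations of Character Sums}\label{app}
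We prove Theorem~\ref{thm:trace}. In this appendix, $\F$ is a finite field of characteristic $p$ with $q$ elements, and $\psi$ is a nontrivial additive character of $\F$.

\subsection{The Kloosterman Matrix}
On $\ell^2(\F^\times)$, let $E_h$ be multiplication by $\psi(h/b)$, and let
\begin{equation*}
K(b,b')=\frac1q\sum_{z\in\F^\times}\psi\Bigl(bz+\frac{b'}z\Bigr).
\end{equation*}
The matrix $K$ is real and symmetric, and $|K(b,b')|\le2q^{-1/2}$ by Weil's bound. It is a contraction, being composed of two Fourier transforms, an inversion, and restrictions to $\F^\times$. Put
\begin{equation}\label{eq:tau}
\tau(\bh)\coloneqq\tr(E_{h_1}K\cdots E_{h_J}K)=q^{-J}\sum_{b,z\in(\F^\times)^J}\psi\Bigl(\sum_{i\bmod J}\Bigl(\frac{h_i}{b_i}+b_iz_i+\frac{b_{i+1}}{z_i}\Bigr)\Bigr).
\end{equation}
When $\F=\F_p$, the substitutions $b=1/a$ and $z=1+1/x$ give
\begin{equation*}
U_1(a,a')=\frac1p\sum_{x\ne0,-1}\psi\Bigl(\frac1{ax}-\frac1{a'(x+1)}\Bigr)=\psi(-b)K(b,b')\psi(-b')-\frac1p.
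\end{equation*}
The constant matrix $1/p$ has trace norm at most $1$. The factors $\psi(-b)$ commute with $E_h$ and cancel between $U_1$ and $U_1^*$. Hence
\begin{equation}\label{eq:ttau}
|t(\bh;\psi)-\tau(\bh)|\le J.
\end{equation}

Let $n=2k$ and $\T=\mathbb{G}_m^n$. Let $\sigma_j=1$ for $j\le k$ and $\sigma_j=-1$ for $j>k$. Define two closed cones in $\T$ by
\begin{equation*}
\mathcal{X}=\Bigl\{b:\sum_j\frac{\sigma_j}{b_j}=0\Bigr\},\qquad\mathcal{Y}=\Bigl\{b\in\mathcal{X}:\prod_{i\ne j}(b_i^4-b_j^4)=0\text{ for every }j\Bigr\}.
\end{equation*}
On $\mathcal{Y}$, the $b_j^4$ take at most $k$ distinct values, so $|\mathcal{Y}(\F)|\ll_kq^k$. Expanding $|\tau|^{2k}$ as a trace on $\ell^2(\T(\F))$ and summing over $\bh$, we obtain
\begin{equation}\label{eq:moment}
q^{-J}\sum_{\bh\in\F^J}|\tau(\bh)|^{2k}=\tr\mathsf{A}^J,\qquad\mathsf{A}\coloneqq\one_{\mathcal{X}}K^{\otimes n}\one_{\mathcal{X}}.
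\end{equation}

\subsection{Perverse Sheaves}
We use mixed $\overline\Q_\ell$-complexes, with $\ell\ne p$ and a fixed isomorphism $\overline\Q_\ell\cong\C$. Let $\jmath\colon\T\to\mathbb{A}^n$ be the inclusion, and let $\iota$ be coordinatewise inversion on $\T$. A complex is \emph{monodromic} if its cohomology sheaves are tame local systems on all orbits of the scaling action of $\mathbb{G}_m$. We need four facts.
\begin{enumerate}
\item[(S1)] Let $\FT$ be the Fourier transform on $\mathbb{A}^n$, shifted by $[n]$ and twisted by $(n/2)$. It acts on trace functions as the unitary Fourier transform. It preserves perversity, simplicity, purity and weight, and $\FT^2=[-1]^*$. See~\cite{KL85,Lau87}.
\item[(S2)] A simple mixed perverse sheaf $\mathscr{G}$ is pure. Suppose that it has weight $w$, and that $i$ is the inclusion of a closed subset not containing its support. Then all simple constituents of $i_*i^*\mathscr{G}$ have weight at most $w-1$. Indeed, ${}^pH^m(i^*\mathscr{G})$ vanishes for $m\ge0$ and has weights at most $w+m$. See~\cite[5.1.14, 5.3.4, 5.4.1]{BBD82}.
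\item[(S3)] Over $\overline\F$, a complex has a singular support $\Sing$, which is a closed conical subset of the cotangent bundle~\cite{Bei16,Bar23}. It is of local nature, it is compatible with isomorphisms, and its base is the support. For a nonzero local system on a smooth closed subvariety, it is the conormal bundle.
\item[(S4)] Being monodromic passes to simple constituents and to Fourier transforms. If $\mathscr{G}$ is monodromic on $\mathbb{A}^n$, then $(x,\xi)\in\Sing(\mathscr{G})$ if and only if $(\xi,x)\in\Sing(\FT\mathscr{G})$. See~\cite[Theorem~1.2, Lemma~2.4, Proposition~2.5]{Zho24}. Signs play no role, since both sets are conical in each variable.
\end{enumerate}
For a simple monodromic perverse sheaf $\mathscr{G}$ on $\T$, put
\begin{equation*}
\mathscr{G}^\dagger\coloneqq\jmath^*\,\FT\,\jmath_{!*}\,\iota^*\,\jmath^*\,\FT\,\jmath_{!*}\,\mathscr{G}.
\end{equation*}
This is either zero, or simple and monodromic of the same weight as $\mathscr{G}$.

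\subsection{An Uncertainty Principle}
\begin{lemma}\label{lem:uncertainty}
Let $p>8k$. If $\mathscr{G}$ and $\mathscr{G}^\dagger$ are both supported in $\mathcal{X}$, then both are supported in $\mathcal{Y}$.
\end{lemma}

\begin{proof}
We work over $\overline\F$. Take an irreducible component of the support of $\mathscr{G}$. Let $Z$ be a smooth dense open subset of it that meets no other component and on which $\mathscr{G}$ is a shifted local system. Let $\Lambda$ be the set of $(b,\xi)$ in the conormal bundle of $Z$ with all $\xi_j\ne0$. Since $Z\subset\mathcal{X}$, the covector $(\sigma_jb_j^{-2})_j$ is conormal to $Z$ at $b$. Thus $\Lambda$ surjects onto $Z$.

We follow a point of $\Lambda\subset\Sing(\mathscr{G})$ through the definition of $\mathscr{G}^\dagger$. By (S3) and (S4), and up to signs,
\begin{equation*}
(b,\xi)\xmapsto{\ \FT\ }(\xi,b)\xmapsto{\ \iota\ }(\xi^{-1},b\xi^2)\xmapsto{\ \FT\ }(b\xi^2,\xi^{-1}),
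\end{equation*}
with products taken coordinatewise. Each base point lies in $\T$. Hence $b\xi^2$ lies in the support of $\mathscr{G}^\dagger$, and so in $\mathcal{X}$. Moreover, neither restriction $\jmath^*$ gives zero, so $\jmath_{!*}$ undoes both of them and (S1) gives $\mathscr{G}^{\dagger\dagger}\cong\mathscr{G}$. By symmetry, it suffices to prove that $Z\subset\mathcal{Y}$.

Put $y_j=\sigma_j\xi_j$. For a Laurent polynomial $f(b,y)$ in two variables, let $[f]=\sum_j\sigma_jf(b_j,y_j)$. The Poisson bracket of the cotangent bundle satisfies $\{[f],[g]\}=[\{f,g\}]$, where $\{f,g\}=f_bg_y-f_yg_b$. We have shown that $[f_1]$ and $[f_2]$ vanish on $\Lambda$, where
\begin{equation*}
f_1=b^{-1},\qquad f_2=b^{-1}y^{-2}.
\end{equation*}
Now $\Lambda$ is a smooth Lagrangian subvariety. The Hamiltonian vector field of a function vanishing on $\Lambda$ is therefore tangent to $\Lambda$, in any characteristic. It follows that $[f]$ vanishes on $\Lambda$ for every $f$ in the Lie algebra generated by $f_1$ and $f_2$.

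With $\alpha=b^{-2}y^{-1}$ and $\beta=b^{-2}y^{-3}$, a direct calculation gives
\begin{equation*}
\{f_1,f_2\alpha^u\}=(u+2)f_2\alpha^{u+1},\qquad\{f_2,f_2\alpha^u\beta^v\}=-(3u+v)f_2\alpha^u\beta^{v+1}.
\end{equation*}
Since $p>4n$, the Lie algebra contains $f_2\alpha^u\beta^v$ for $1\le u\le n$ and $0\le v<n$. Thus at each point of $\Lambda$,
\begin{equation*}
\sum_j\sigma_jf_2(b_j,y_j)\,\alpha_j\,G(\alpha_j,\beta_j)=0
\end{equation*}
for every polynomial $G$ of degree less than $n$, where $(\alpha_j,\beta_j)$ is the value of $(\alpha,\beta)$ at $(b_j,y_j)$. If one of these $n$ points differed from all the others, we could choose $G$ to vanish at the others only. The sum would then have a single nonzero term, which is impossible. So every $j$ has a partner $i\ne j$ with $(\alpha_i,\beta_i)=(\alpha_j,\beta_j)$. As $\beta/\alpha^3=b^4$, this means that $b\in\mathcal{Y}$.
\end{proof}

\subsection{Iteration}
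\begin{proposition}\label{prop:moment}
If $p>8k$ and $J=8k+2$, then $\sum_{\bh\in\F^J}|\tau(\bh)|^{2k}\ll_kq^J$.
\end{proposition}

\begin{proof}
Write $\mathsf{A}=\mathsf{A}_0+\mathsf{B}$ with $\mathsf{A}_0=\one_{\mathcal{Y}}K^{\otimes n}\one_{\mathcal{Y}}$. All three operators are self-adjoint. By Weil's bound,
\begin{equation*}
\|\mathsf{A}_0\|_J^2\le\|\mathsf{A}_0\|_2^2\le|\mathcal{Y}(\F)|^2(4/q)^n\ll_k1.
\end{equation*}
In view of~\eqref{eq:moment}, it remains to show that $\|\mathsf{B}\|_J\ll_k1$.

The operators $\one_{\mathcal{X}}$, $\one_{\mathcal{Y}}$ and $K^{\otimes n}$ act on the Grothendieck group of complexes on $\T$. The last acts as $\jmath^*\FT\jmath_!\iota^*\jmath^*\FT\jmath_!$. These actions are compatible with trace functions over all finite extensions of $\F$. Let $\mathsf{W}_w$ be the subgroup generated by the simple monodromic perverse sheaves of weight at most $w$. By (S1), (S2) and (S4), all three operators preserve $\mathsf{W}_w$.

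Let $\mathscr{G}$ be a generator of weight $w$. Applying (S2) to the complement of $\T$, we may replace $\jmath_!$ by $\jmath_{!*}$ up to terms of lower weight. Thus
\begin{equation*}
K^{\otimes n}[\mathscr{G}]\equiv[\mathscr{G}^\dagger]\pmod{\mathsf{W}_{w-1}}.
\end{equation*}
If $\mathscr{G}$ or $\mathscr{G}^\dagger$ is not supported in $\mathcal{X}$, then $\mathsf{A}[\mathscr{G}]$ and $\mathsf{A}_0[\mathscr{G}]$ both lie in $\mathsf{W}_{w-1}$, by (S2). Otherwise Lemma~\ref{lem:uncertainty} shows that both are congruent to $[\mathscr{G}^\dagger]$. In every case,
\begin{equation}\label{eq:drop}
\mathsf{B}\,\mathsf{W}_w\subset\mathsf{W}_{w-1}.
\end{equation}

Fix $b_0\in\T(\F)$ and a character $\chi$ of $\F^\times$. Let $f_\chi$ be the function supported on $\F^\times b_0$ with $f_\chi(\lambda b_0)=\chi(\lambda)$. Up to sign, it is the trace function of a shifted Kummer sheaf on $\mathbb{G}_mb_0$, which is a generator of $\mathsf{W}_1$. As $J/2=2n+1$, the inclusion~\eqref{eq:drop} shows that $\mathsf{B}^{J/2}f_\chi$ is the trace function of an element of $\mathsf{W}_{-2n}$. The Frobenius eigenvalues on the stalks of the perverse sheaves occurring in this element have modulus at most $q^{-n}$.

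We also need to bound the number of eigenvalues. By definition, $(\mathsf{B}^{J/2}f_\chi)(b)$ is a signed sum of $2^{J/2}$ normalised character sums. Each has the form $\sum\chi(\lambda)\psi(\cdots)$, and is taken over a variety for which the number of variables, the number of equations and all degrees are $O_k(1)$. By Katz~\cite[Theorem~12]{Kat01}, these sums have total Betti number $O_k(1)$, uniformly in $p$, $\psi$, $\chi$, $b$ and $b_0$. The two descriptions agree over every finite extension of $\F$, so all eigenvalues of modulus greater than $q^{-n}$ cancel. Hence
\begin{equation*}
(\mathsf{B}^{J/2}f_\chi)(b)\ll_kq^{-n}.
\end{equation*}
The average of $f_\chi$ over $\chi$ is the delta function at $b_0$. Every entry of $\mathsf{B}^{J/2}$ is therefore $O_k(q^{-n})$. There are fewer than $q^{2n}$ entries, so $\|\mathsf{B}\|_J^J=\|\mathsf{B}^{J/2}\|_2^2\ll_k1$.
\end{proof}

\subsection{Stratification}
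We use the general stratification theorem of Fouvry--Katz~\cite[Theorem~2.1]{FK01}; see~\cite{BKW25} for a survey. Let $\mathrm{pr}\colon X\to T$ be a morphism of separated schemes of finite type over $\Z$, and let $f$ be a function on $X$. The theorem provides an integer $N_0$, a constant $C$, and a finite stratification of $T[1/N_0]$ with the following property. For every $p\nmid\ell N_0$ and every nontrivial character $\psi$ of $\F_p$, the cohomology sheaves of $R\mathrm{pr}_!\mathscr{L}_{\psi(f)}$ are lisse on the reduction of each stratum, and their ranks sum to at most $C$.

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Apply this to the projection $\mathbb{A}^J\times\mathbb{G}_m^{2J}\to\mathbb{A}^J$ and the phase in~\eqref{eq:tau}. After refining the stratification and enlarging $N_0$, each stratum is smooth over $\Z[1/N_0]$ of constant relative dimension. Let the $\Phi_i$ define the closure in $\mathbb{A}^J_\Z$ of the union of the strata of relative dimension at most $J-k$. The finitely many $p$ with $p\le8k$ or $p\mid\ell N_0$ are covered by the bound $|t|\le p$.

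For any other $p$, suppose that some $\Phi_i$ does not vanish at $\bh\in\F_p^J$. Let $Z$ be the connected component through $\bh$ of the reduction of its stratum. Then $Z$ is smooth and geometrically irreducible, and $\dim Z>J-k$. Over all extensions $\F=\F_{p^\nu}$, the restriction of $\tau$ to $Z$ is the trace function of a combination $\sum_in_i[\mathscr{F}_i]$ of distinct irreducible lisse sheaves. Here the $n_i$ are nonzero integers with $\sum_i|n_i|\operatorname{rank}\mathscr{F}_i\le C$. By Deligne~\cite[3.3.1, 3.4.1]{Del80}, each $\mathscr{F}_i$ is pure of integer weight.

Suppose that the largest weight $w$ is positive. By the trace formula, Deligne's theorem and Schur's lemma, the quantity
\begin{equation*}
q^{-\dim Z-w}\sum_{x\in Z(\F)}|\tau(x)|^2,\qquad q=p^\nu,
\end{equation*}
has Ces\`aro mean $\sum n_i^2\ge1$ as $\nu\to\infty$, where the sum is over the sheaves of weight $w$. H\"older's inequality then gives
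\begin{equation*}
\sum_{x\in Z(\F)}|\tau(x)|^{2k}\gg q^{\dim Z+k}\ge q^{J+1}
\end{equation*}
for infinitely many $\nu$. This contradicts Proposition~\ref{prop:moment}. All weights are therefore at most $0$, and $|\tau(\bh)|\le C$. The theorem follows from~\eqref{eq:ttau}.
\end{proof}

\end{document}
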